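\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fX}{\mathfrak{X}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Fitt}{Fitt}
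\DeclareMathOperator{\dv}{div}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[subsection]
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Exm}[Def]{Example}
\theoremstyle{plain}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem*{ThmMain}{Theorem \ref{Thm:Main}}
\newtheorem*{CorModels}{Corollary \ref{Cor:Models}}
\newtheorem*{ThmFormal}{Theorem \ref{Thm:Formal}}

\title{Syntomic models of arithmetic schemes and of rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every smooth proper variety over a number field has a proper model over the ring of integers which is flat and a local complete intersection. We also show that every smooth, quasi-compact and quasi-separated rigid space over a discretely valued field or over $\C_p$ has such a formal model, and that these models are cofinal among all formal models. The ground field is not extended, the generic fibre is not changed, and there is no condition on the dimension or the residue characteristic. More generally, a scheme of finite type over a Dedekind domain can be made syntomic by a blow-up that preserves the locus of hypersurface singularities. The proof constructs complete intersection blow-ups of affine space that are invariant under small translations, and then transports them to a given model.
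\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Derived and classical birational geometry agree along quasi-smooth morphisms. The derived blow-up was constructed for quasi-smooth centres in \cite{KR}, and for all centres in \cite{Hek} and \cite{HKR}. For a regular immersion of classical schemes it is the usual blow-up. For other immersions the derived Rees algebra may require infinitely many cells, and its truncation may differ from the classical one \cite[\S\S 6.11, 6.12]{Hek}. Virtual fundamental classes are likewise attached to quasi-smooth morphisms. One would therefore like to reach the quasi-smooth situation by blowing up, without disturbing the part of a scheme that is already good.

For flat morphisms of classical schemes, quasi-smooth means \emph{syntomic}: flat, locally of finite presentation, with local complete intersection fibres. The basic case of the question is then whether a smooth variety over a number field or a $p$-adic field has a syntomic integral model. In this article we prove that it does, and that the same holds for rigid spaces which need not be algebraic.

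\subsection{Integral models}
Let $R$ be a Dedekind domain or a field, with fraction field $K$. We say that an $R$-scheme $U$ of finite type has \emph{hypersurface singularities} if it is syntomic over $R$ and, at each point, the dimension of the fibre of $\Omega_{U/R}$ exceeds the relative dimension by at most one. Smooth $R$-schemes are examples, and so are regular schemes that are flat over $\Z$ (Example \ref{Exm:Regular}). A blow-up is \emph{$U$-admissible} if its centre is disjoint from $U$. Our first result is the following.

\begin{ThmMain}
Let $X$ be an $R$-scheme of finite type and $U\subset X$ an open subscheme with hypersurface singularities.
\begin{enumerate}
\item There is a $U$-admissible blow-up $X'\to X$ such that $X'$ is syntomic over $R$ and $X'\smallsetminus U$ is the support of an effective Cartier divisor.
\item Suppose that $U$ is smooth over $R$, and let $W\subset U$ be a closed subscheme of pure relative dimension with hypersurface singularities. Then $X'$ can be chosen such that the schematic closure $W'$ of $W$ is syntomic over $R$ and $W'\to X'$ is a regular immersion.
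\end{enumerate}
\end{ThmMain}

Here $R$ need not be excellent, and $X$ need not be quasi-projective or separated. In case (2), the derived blow-up of $X'$ in $W'$ is a classical scheme. Part (1) gives:

\begin{CorModels}
Every smooth proper $K$-scheme has a proper syntomic model over $R$. More precisely, every proper flat model has a syntomic blow-up with the same generic fibre.
\end{CorModels}

\subsection{Formal models}
Let $K_0$ be a complete discretely valued field, and let $C$ be the completion of an algebraic extension of $K_0$. This includes $\Q_p$, $\C_p$ and their analogues in equal characteristic. The second result is:

\begin{ThmFormal}
Every quasi-compact admissible formal $\OO_C$-scheme with smooth generic fibre has an admissible blow-up which is syntomic over $\OO_C$. In particular, every smooth, quasi-compact and quasi-separated rigid space over $C$ has a syntomic formal model, and these are cofinal among all of its formal models.
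\end{ThmFormal}

The models that we construct need not be normal, their special fibres need not be reduced, and the construction depends on choices. We make no claim about regular or semistable models.

\subsection{Earlier work}
Resolution of singularities would give regular models. In mixed characteristic it is known up to dimension three \cite{CP}. De Jong's alterations \cite{dJ} give semistable models in every dimension, but they replace the generic fibre by a cover. The same is true of their local counterpart for rigid spaces \cite{Tem}. The existence of semistable models of smooth affinoids is recorded as a folklore conjecture in \cite{Bos}.

Among the results that keep the generic fibre, the closest to ours is the Macaulayfication theorem of \v{C}esnavi\v{c}ius \cite{Ces}, which completes work of Faltings \cite{Fal} and Kawasaki \cite{Kaw}. It gives Cohen--Macaulay integral models; see \cite{MacB} for normal Macaulayfications. Corollary \ref{Cor:Models} replaces `Cohen--Macaulay' by `local complete intersection', by an unrelated method. Along a single valuation, D.~Popescu showed that certain valuation rings of mixed characteristic are filtered colimits of complete intersections \cite{Pop}.

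Over perfect fields, Perry and Schreieder \cite{PS} sketch a proof of resolution when the characteristic is large compared with the dimension. They also report on an anonymous Lean project which proves resolution in every positive characteristic, among other results. We have not seen that project, do not know its full scope, and use neither work.

\subsection{The two problems}
The first problem is to produce complete intersections at all. We start with affine space over $R$, and only blow up intersections of two Cartier divisors that meet properly. These are quasi-smooth centres, so the complete intersection property is never lost. To make a polynomial $P$ into a monomial in such divisors, we write it as a sum of monomials in other polynomials, without cancellation along a suitable set of valuations. The auxiliary polynomials needed for this have smaller degree than $P$, and so the process stops.

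The second problem is that this procedure changes the generic fibre and depends on global coordinates. To solve it we add a variable $\rho$, and replace each $P$ by the ideal generated by the coefficients of $P(x+\rho u)$ as a polynomial in $u$. The resulting blow-up $Z$ of $\A^N\times\A^1$ is trivial where $\rho\neq0$, and the translations $x\mapsto x+\rho u$ act on it. Up to such a translation it has the same local rings as the previous model, so it is still a complete intersection.

Now let $t$ be a local equation for the boundary of $X$, and map $X$ to $\A^N\times\A^1$ with $\rho=t^n$. For large $n$, the ball of radius $|t^n|$ around a point of $U$ has at worst hypersurface reduction. We deduce that the strict transform of $X$ is syntomic over $Z$ modulo translations. By invariance, this strict transform depends only on the map modulo $t^n$. The local constructions can therefore be glued, even on a rigid space without meromorphic functions.

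Several of the ingredients have a history. The expansions of \S\ref{Par:Exp} are a form of MacLane's key polynomials \cite{ML} and of the minimal pairs of \cite{APZ}. Adding functions until a toric modification suffices is the theme of Teissier's programme \cite{Tei} and of Tevelev's tropical compactifications \cite{Tev}. Closing a set of polynomials under operations that lower the degree is familiar from real quantifier elimination, and saturation by differential operators is standard in resolution \cite{Vil}. The computation in \S\ref{Par:Dil} is the one behind N\'eron's smoothening \cite[Ch.~3]{BLR}.

\subsection{Conventions}
From here on all schemes are classical, and products are taken over $R$. Valuations are written additively and may have any rank. A Noetherian scheme is \emph{lci} if its local rings are complete intersections. We use the following results.

\begin{enumerate}[label=(F\arabic*)]
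\item\label{F:CI} Complete intersection local rings are Cohen--Macaulay, and their quotients by regular sequences are complete intersections. A quotient of a regular local ring is a complete intersection if and only if the kernel is generated by a regular sequence \cite[\S 2.3]{BH}.
\item\label{F:Avr} For a flat local map $A\to B$ of Noetherian local rings, $B$ is a complete intersection if and only if $A$ and $B/\mathfrak m_AB$ are \cite{Avr}. In particular, an $R$-scheme of finite type is syntomic if and only if it is flat and lci.
\item\label{F:Adm} On a Noetherian scheme, a composition of $U$-admissible blow-ups is a $U$-admissible blow-up. A decomposition of $U$ into disjoint open subsets extends to a decomposition of some $U$-admissible blow-up \cite[I, \S 5.1]{RG}.
\item\label{F:Flat} Let $S\to M$ be a morphism of finite type of Noetherian schemes which is flat over an open subset $M^\circ\subset M$. Then there is an $M^\circ$-admissible blow-up of $M$ over which the strict transform of $S$ is flat \cite[I, Thm.\ 5.2.2]{RG}.
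\end{enumerate}

\subsection{Summary}
In \S\ref{Sec:Arr} we introduce regular arrangements, which take the place of normal crossings divisors. In \S\ref{Sec:Mon} we make any finite set of polynomials monomial with respect to such an arrangement. The invariant blow-up $Z$ is constructed in \S\ref{Sec:Inv}, and pulled back to affine schemes in \S\ref{Sec:Slices}. The two main theorems are proved in \S\ref{Sec:Models} and \S\ref{Sec:Formal}.

\section{Regular arrangements}\label{Sec:Arr}
In this section, $Y$ is an integral Noetherian lci scheme.

\subsection{Elementary blow-ups}
\begin{Def}
A \emph{regular arrangement} on $Y$ is a finite family $D=(D_i)$ of effective Cartier divisors such that, for each $y\in Y$, local equations of the $D_i$ passing through $y$ form a regular sequence in $\OO_{Y,y}$. A Cartier divisor is \emph{monomial} if it is a $\Z$-linear combination of the $D_i$.
\end{Def}

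The $D_i$ may be empty, reducible or non-reduced. For a set $J$ of indices, put $D_J\coloneqq\bigcap_{i\in J}D_i$, with $D_\varnothing=Y$. By \ref{F:CI}, the scheme $D_J$ is Cohen--Macaulay, and thus has no embedded points.

Let $i\neq j$, and let $p:Y'\to Y$ be the blow-up in $D_i\cap D_j$, with exceptional divisor $E$. Put $D_k'\coloneqq p^*D_k-E$ for $k\in\{i,j\}$, and $D_k'\coloneqq p^*D_k$ otherwise. We call $Y'$, together with $E$ and the $D_k'$, an \emph{elementary blow-up} of $(Y,D)$.

\begin{Lem}\label{Lem:Elem}
The scheme $Y'$ is integral and lci, and $E$ together with the $D'_k$ is a regular arrangement. Monomial divisors pull back to monomial divisors, and $D_i'\cap D_j'=\varnothing$.
\end{Lem}

\begin{proof}
We only have to look over a point $y\in D_i\cap D_j$. Let $t_k\in\OO_{Y,y}$ be equations for the divisors through $y$. Since $t_i,t_j$ is a regular sequence, the blow-up of $\Spec\OO_{Y,y}$ is covered by the spectrum of $\OO_{Y,y}[s]/(t_j-st_i)$ and by the symmetric chart. The first chart is lci by \ref{F:CI} and \ref{F:Avr}. On it, the divisors $E,D_i',D_j'$ have equations $t_i,1,s$.

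Consider a point of this chart over $y$, and let $k$ run through the other indices with $y\in D_k$. In the local ring of $\OO_{Y,y}[s]$ at this point, the sequence $(t_j,t_i,(t_k)_k)$ is regular. It stays regular when we append $s$, if $s$ vanishes at the point. Replacing $t_j$ by $t_j-st_i$ changes neither the ideal nor the length of the sequence, so the new sequence is regular as well. This proves the condition on the arrangement. The other claims are clear.
\end{proof}

\subsection{Ordered families}
We call a finite family of monomial divisors, given with their coefficients, \emph{ordered} if for each $y\in Y$ their coefficient vectors, restricted to the indices $i$ with $y\in D_i$, are totally ordered. For an ordered family, any divisor obtained by taking coefficientwise minima and maxima is monomial, and coincides near each point with a member of the family. The following is a version of the principalization of monomial ideals, as in \cite{Gow}.

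\begin{Lem}\label{Lem:Order}
Every finite family of monomial divisors becomes ordered after finitely many elementary blow-ups.
\end{Lem}

\begin{proof}
Let $F=\sum a_iD_i$. Call $(i,j)$ a \emph{conflict} of weight $a_i-a_j$ if $a_i>0>a_j$ and $D_i$ meets $D_j$. We must remove all conflicts from the finitely many differences of members of the family.

Under the blow-up in $D_i\cap D_j$, the divisor $E$ gets coefficient $a_i+a_j$, and the other coefficients stay the same. If $E$ meets $D_k'$, then $D_k$ meets both $D_i$ and $D_j$. Hence a divisor without conflicts does not acquire any, and it is enough to treat a single $F$.

Blow up a conflict $(i,j)$ of maximal weight. This conflict disappears, and every new conflict involves $E$. If $a_i+a_j>0>a_k$ and $E$ meets $D_k'$, then $(i,k)$ was a conflict, and its weight is larger than that of the new one. The case $a_k>0>a_i+a_j$ is symmetric. So the number of conflicts of maximal weight drops, and we conclude by induction.
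\end{proof}

\section{Monomial models of affine space}\label{Sec:Mon}
We now show that any finite set of polynomials over $R$ becomes monomial on a suitable lci modification of affine space. The first two paragraphs concern polynomials in one variable $x$ over a field $L$, with algebraic closure $\bar L$.

\subsection{Radial valuations}
\begin{Def}
Let $a\in\bar L$. A valuation $w$ of $\bar L(x)$ is \emph{radial at $a$} if
\[
w\Big(\sum\nolimits_i c_i(x-a)^i\Big)=\min_i w\big(c_i(x-a)^i\big)
\]
for all polynomials with coefficients $c_i\in\bar L$. For non-constant $G\in L[x]$, a valuation of $L(x)$ is \emph{$G$-radial} if it is the restriction of a valuation which is radial at a root of $G$.
\end{Def}

\begin{Lem}\label{Lem:Retract}
Let $G_1,\dots,G_l\in L[x]$ be non-constant, with $l\geq1$, and let $\xi$ be a valuation of $L(x)$. Then there is a valuation $\xi'$, which is $G_i$-radial for some $i$, such that $\xi'=\xi$ on $L$ and on all the $G_j$, and $\xi'\leq\xi$ on $L[x]$.
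\end{Lem}

\begin{proof}
Extend $\xi$ to $\bar L(x)$. Among the roots of $G_1\cdots G_l$, choose $a$ with $\xi(x-a)$ maximal. By Gauss's lemma, the formula $w(\sum c_i(x-a)^i)\coloneqq\min_i\xi(c_i(x-a)^i)$ defines a valuation. It is radial at $a$, agrees with $\xi$ on $\bar L$, and is at most $\xi$ on polynomials. For any root $b$ we have $\xi(x-a)\geq\xi(x-b)$, and therefore $\xi(a-b)\geq\xi(x-b)$. Thus
\[
w(x-b)=\min\{\xi(x-a),\xi(a-b)\}\geq\xi(x-b),
\]
and equality follows. We can take for $\xi'$ the restriction of $w$.
\end{proof}

\subsection{Expansions}\label{Par:Exp}
\begin{Def}
Let $P,G\in L[x]$, with $P\neq0$ and $G$ non-constant. An \emph{expansion of $P$ along $G$} is an identity $P=\sum_k m_k$ in which each term $m_k$ is a non-zero product of copies of $G$ and of polynomials of degree less than $\deg G$. It is \emph{valid} at a valuation $\xi$ if $\xi(m_k)\geq\xi(P)$ for all $k$. A finite set of expansions is \emph{complete} if at each $G$-radial valuation one of them is valid.
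\end{Def}

\begin{Prop}\label{Prop:Exp}
There is a complete set of expansions of $P$ along $G$.
\end{Prop}

\begin{proof}
Fix a root $a$ of $G$ and a valuation $w$ which is radial at $a$. We first find an expansion that is valid at $w$.

For $0\neq f=\sum c_i(x-a)^i$, let $d(f)$ be the largest $i$ with $w(c_i(x-a)^i)=w(f)$. Then $d(fg)=d(f)+d(g)$ and $d(G)\geq d(x-a)=1$. Choose $Q\in L[x]$ of least degree with $d(Q)>0$. We have $\deg Q\leq\deg G$, and in case of equality we take $Q=G$. Write
\begin{equation}\label{Eq:Qadic}
P=\sum\nolimits_i f_iQ^i,\qquad f_i\in L[x],\quad \deg f_i<\deg Q,
\end{equation}
and omit the zero terms. This is an expansion along $G$. By minimality of $Q$ we have $d(f_i)=0$, so the numbers $d(f_iQ^i)=i\,d(Q)$ are distinct.

Let $\mu$ be the least value of $w$ on the terms of \eqref{Eq:Qadic}, and let $e$ be the largest value of $d$ on the terms of value $\mu$. Expand all terms in powers of $x-a$. Exactly one of them has a part of degree $e$ of value $\mu$, and for the others this part has larger value. Hence $w(P)\leq\mu$, so \eqref{Eq:Qadic} is valid at $w$.

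The set of valuation rings of $\bar L(x)$ is compact in the constructible topology, in which the sets $\{w\mid w(f)\geq w(g)\}$ are open and closed. The valuations radial at $a$ are cut out by the conditions $w(c_i(x-a)^i)\geq w(\sum_j c_j(x-a)^j)$, so they form a compact subset. Each expansion is valid on an open subset. Therefore finitely many expansions suffice for $a$, and $G$ has finitely many roots.
\end{proof}

\subsection{Adding a polynomial}
Let $B=R[x_1,\dots,x_N]$. For a finite set $\PP\subset B\smallsetminus\{0\}$, write $\langle\PP\rangle$ for the subgroup of $(\Frac B)^\times$ generated by $\PP$ and $K^\times$.

\begin{Def}
A \emph{monomial model} for $\PP$ is a proper birational morphism $Y\to\Spec B$ from an integral lci scheme, together with a regular arrangement $D$ on $Y$, such that:
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} the divisor $\dv(P)$ is monomial for each $P\in\PP$;
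\item\label{M2} $Y$ is covered by open subsets $\Spec A$ such that $A$ is generated as a $B$-algebra by elements of $\langle\PP\rangle$, and each $D_i$ has an equation on $\Spec A$ which lies in $\langle\PP\rangle$;
\item\label{M3} there is an effective monomial divisor $F$ such that $\OO_Y(-F)$ is ample.
\end{enumerate}
\end{Def}

An elementary blow-up of a monomial model is a monomial model. For \ref{M2} one uses the charts $A[t_j/t_i]$ and $A[t_i/t_j]$, and for \ref{M3} the divisor $n\,p^*F+E$ with $n$ large.

Suppose now that $N\geq1$. Write $B=B'[x]$ with $x=x_N$, put $L\coloneqq\Frac B'$, and let `degree' mean degree in $x$.

\begin{Prop}\label{Prop:Add}
Suppose that $\PP$ contains $x$ and has a monomial model. Let $0\neq P\in B$. Assume that for each $G\in\PP$ of positive degree there is a complete set of expansions of $P$ along $G$ whose terms are products of integer powers of elements of $\PP$. Then $\PP\cup\{P\}$ has a monomial model.
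\end{Prop}

\begin{proof}
List all these expansions, for all $G$, as $P=\sum_k m_{e,k}$. Let $(Y,D)$ be a monomial model for $\PP$. The divisors $\dv(m_{e,k})$ are monomial, and by Lemma \ref{Lem:Order} we may assume that they are ordered. Put
\[
\Delta\coloneqq\max_e\min_k\dv(m_{e,k}),\qquad H\coloneqq\dv(P)-\Delta .
\]
Near a given point there is an $e$ such that $\Delta\leq\dv(m_{e,k})$ for all $k$. It follows that $H$ is an effective Cartier divisor.

We claim that $H$ contains no generic point $\eta$ of any $D_J$. Choose a chart $\Spec A$ around $\eta$ as in \ref{M2}, and a valuation $\xi$ of $L(x)$ which dominates $\OO_{Y,\eta}$. Apply Lemma \ref{Lem:Retract} to the elements of $\PP$ of positive degree. This gives a valuation $\xi'$ which is $G$-radial for some $G\in\PP$, and which agrees with $\xi$ on $B'$ and on $\langle\PP\rangle$.

Since $x\in\PP$, the ring $A$ is generated by $B'$ and by elements of $\langle\PP\rangle$. Thus $\xi'\geq0$ on $A$. Each element of $A$ is of the form $f/g$ with $f\in L[x]$ and $g\in\langle\PP\rangle$, so also $\xi'\leq\xi$ on $A$. Hence the centre $\eta'$ of $\xi'$ on $\Spec A$ is a generization of $\eta$. For $i\in J$, the equation of $D_i$ has the same positive value under $\xi$ and $\xi'$, so $\eta'\in D_J$. As $\eta$ is a generic point of $D_J$, we get $\eta'=\eta$.

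By completeness, one of the expansions, say the $e$-th, is valid at $\xi'$. Let $\delta$ be an equation of $\Delta$ at $\eta$. There is a $k$ with $\dv(m_{e,k})\leq\Delta$ near $\eta$, and therefore
\[
\xi'(P)\leq\xi'(m_{e,k})\leq\xi'(\delta).
\]
Since $\xi'$ dominates $\OO_{Y,\eta}$, the equation $P/\delta$ of $H$ is a unit at $\eta$. This proves the claim.

The $D_J$ have no embedded points, so a local equation of $H$ is a non-zero divisor on each of them. Thus $D$ together with $H$ is a regular arrangement. For this arrangement $\dv(P)=\Delta+H$ is monomial. On each chart of \ref{M2}, the divisor $H$ has an equation in $\langle\PP\cup\{P\}\rangle$.
\end{proof}

\subsection{Existence}
We need monomial models for sets that are closed under two operations. Give $B$ a grading by an abelian group, with $R$ in degree zero and all variables homogeneous. Write $P_\lambda$ for the homogeneous components of $P$, and $\partial^{(\alpha)}$ for the Hasse derivatives, defined by $P(x+u)=\sum_\alpha\partial^{(\alpha)}P(x)\,u^\alpha$.

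Call a subset of $B\smallsetminus\{0\}$ \emph{stable} if it contains the non-zero homogeneous components and the non-zero Hasse derivatives of its elements. A finite set has a finite stable closure, since derivatives lower the total degree. Neither operation raises the degree in any variable.

\begin{Thm}\label{Thm:Mon}
Every finite subset of $B\smallsetminus\{0\}$ is contained in a finite stable set which has a monomial model.
\end{Thm}

\begin{proof}
We use induction on $N$. For $N=0$, take $Y=\Spec R$ and let the $D_i$ be the closed points at which one of the given elements vanishes.

Let $N\geq1$, and keep the notation $B=B'[x]$. Add $x$ to the given set and take the stable closure. Call the result $\QQ_d$, where $d$ is the largest degree that occurs. For $m=d,\dots,1$ we enlarge $\QQ_m$ to a finite stable set $\QQ_{m-1}$, as follows.

For each pair $G,P\in\QQ_m$ with $\deg G=m\leq\deg P$, choose a complete set of expansions of $P$ along $G$, by Proposition \ref{Prop:Exp}. Apart from $G$, the terms involve finitely many factors $f\in L[x]$ of degree less than $m$. Write each of them as $f_0/b$ with $f_0\in B$ and $b\in B'$. Let $\QQ_{m-1}$ be the stable closure of $\QQ_m$ together with all these $f_0$ and $b$. Every new element has degree less than $m$.

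By induction, $\QQ_0\cap B'$ is contained in a finite stable set $\PP'\subset B'$ with a monomial model $(Y',D')$. The set $\PP\coloneqq\QQ_0\cup\PP'$ is stable. List its elements of positive degree as $P_1=x,P_2,\dots,P_l$, in order of non-decreasing degree, and put $\PP_j\coloneqq\PP'\cup\{P_1,\dots,P_j\}$. Then $Y'\times\A^1$, with the divisors $D'_i\times\A^1$ and $Y'\times\{0\}$, is a monomial model for $\PP_1$.

Let $i<j$ and $m\coloneqq\deg P_i$. Both $P_i$ and $P_j$ lie in $\QQ_m$, since only elements of smaller degree were added afterwards. So we have chosen a complete set of expansions of $P_j$ along $P_i$. Its terms are products of integer powers of $P_i$ and of elements of $\PP$ of degree less than $m$, all of which lie in $\PP_{j-1}$. By Proposition \ref{Prop:Add} and induction on $j$, each $\PP_j$ has a monomial model.
\end{proof}

\section{Invariant blow-ups}\label{Sec:Inv}
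Fix a split torus $T=\G_m^r$ over $R$ which acts diagonally on $\A^N$. From now on, put
\[
B\coloneqq R[x_1,\dots,x_N,\rho],\qquad M\coloneqq\Spec B=\A^N\times\A^1 .
\]

\subsection{The group of small translations}
Let $\bG$ be the scheme $T\times\G_m\times\A^N$, with the group law
\[
(\tau',\sigma',u')(\tau,\sigma,u)=(\tau'\tau,\ \sigma'\sigma,\ u+\sigma\tau^{-1}u').
\]
It is smooth over $R$, and acts on $M$ by
\[
a:\bG\times M\to M,\qquad(\tau,\sigma,u)\cdot(x,\rho)=(\tau(x+\rho u),\ \sigma\rho).
\]
The action of $T\times\G_m$ is a $\Z^{r+1}$-grading on $B$. For $f\in B$ we have
\begin{equation}\label{Eq:Coaction}
a^*f=\sum_{\lambda,\alpha}\big(\rho^{|\alpha|}\partial^{(\alpha)}f_\lambda\big)\,(\tau,\sigma)^\lambda u^\alpha ,
\end{equation}
where the derivatives are taken in the variables $x_i$.

\begin{Rem}
Put $x'=x+\rho u$. Then $R[x,\rho,u]=R[x,x'][u,\rho]/(\rho u-(x'-x))$ is the extended Rees algebra of the diagonal of $\A^N$, with $\rho$ in the role of $t^{-1}$ in \cite[\S 6.9]{Hek}. So the action groupoid of the translations is the deformation to the normal cone of the diagonal.
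\end{Rem}

Let $J(f)\subset B$ be the ideal generated by the coefficients in \eqref{Eq:Coaction}. An ideal $\fb$ is \emph{invariant} if $J(f)\subset\fb$ for all $f\in\fb$. Equivalently, its inverse images under $a$ and under the projection $\bG\times M\to M$ agree. By the axioms of a coaction, $J(f)$ is the smallest invariant ideal that contains $f$.

If $\fb$ is invariant, then $\bG$ acts on $Z=\Bl_\fb M$, because blow-ups commute with flat base change. For a point $z$ of any $R$-scheme $S$, write $\gamma(z)$ for the generic point of the fibre of $\bG\times S\to S$ over $z$. For $z\in Z$, let $z^\natural\in Z$ be the image of $\gamma(z)$ under the action. We call it the \emph{generic translate} of $z$.

\subsection{Invariant principalization}
\begin{Def}
Let $\fa\subset B$ be a non-zero ideal. An ideal $\fb\subset B$ is \emph{adapted} to $\fa$ if it is invariant and contains a power of $\rho$, the blow-up $Z=\Bl_\fb M$ is lci, and $\fa\OO_Z$ is invertible at $z^\natural$ for every $z\in Z$.
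\end{Def}

An ideal that is adapted to a product of ideals is adapted to each factor.

\begin{Thm}\label{Thm:Inv}
For every non-zero ideal $\fa\subset B$ there is an ideal adapted to $\fa$.
\end{Thm}

\begin{proof}
By Theorem \ref{Thm:Mon}, there is a finite stable set $\PP$, containing $\rho$ and generators of $\fa$, with a monomial model $(Y,D)$. For $P\in\PP$, the non-zero coefficients in \eqref{Eq:Coaction} have monomial divisors, by stability. By Lemma \ref{Lem:Order} we may therefore assume that $\fa\OO_Y$ and all the $J(P)\OO_Y$ are invertible.

Take $F$ as in \ref{M3}, and replace it by a multiple such that $\OO_Y(-F)$ is very ample. Since $B$ is normal, $\fc\coloneqq\Gamma(Y,\OO_Y(-F))$ is an ideal of $B$. We have $\fc\OO_Y=\OO_Y(-F)$ and $Y=\Bl_\fc M$. Let $\fb$ be the sum of the $J(c)$ for $c\in\fc$, and put $Z\coloneqq\Bl_\fb M$. We will show that for each $z\in Z$, the local ring $\OO_{Z,z^\natural}$ is a local ring of $Y$.

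Choose a valuation $\xi$ of $\Frac B$ which dominates $\OO_{Z,z}$. Extend it to the function field of $\bG\times Z$ by taking the minimum over the coefficients of a Laurent polynomial in $\tau,\sigma,u$. This extension has centre $\gamma(z)$. Its composition $\xi^\natural$ with $a^*$ is thus a valuation of $\Frac B$ with centre $z^\natural$ on $Z$, and
\[
\xi^\natural(f)=\min\{\xi(g)\mid g\in J(f)\}\qquad\text{for }f\in B.
\]
For $g\in J(f)$ we have $J(g)\subset J(f)$, and hence $\xi^\natural(g)\geq\xi^\natural(f)$. So $f$ has minimal value among the elements of $J(f)$.

Let $y$ be the centre of $\xi^\natural$ on $Y$, and put $O\coloneqq\OO_{Y,y}$. For $P\in\PP$, the ideal $J(P)O$ is principal, and $P$ is an element of it of minimal value. Therefore
\begin{equation}\label{Eq:Generator}
J(P)O=PO .
\end{equation}
Let $O'$ be the localization of $O[\tau^{\pm1},\sigma^{\pm1},u]$ at the elements that have a unit coefficient. By \eqref{Eq:Generator}, $a^*P/P$ is a unit of $O'$. Hence so is $a^*m/m$, for every $m\in\langle\PP\rangle$. If $\Spec A$ is a chart around $y$ as in \ref{M2}, it follows that $a^*A\subset O'$. We have $\fc A=mA$ for some $m\in\langle\PP\rangle$, and so $a^*c\in mO'$ for all $c\in\fc$.

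A Laurent polynomial with a unit coefficient is a non-zero divisor over any ring, in particular over $O/mO$. So all coefficients of $a^*c$ lie in $mO$. This shows that
\[
\fb O=\fc O .
\]
In particular $\fb O$ is invertible, so $O$ dominates a local ring of $Z$. This local ring is $\OO_{Z,z^\natural}$, because $\xi^\natural$ dominates $O$. Conversely, $\fb\OO_{Z,z^\natural}$ is principal, and by the last display its minimal value is attained on $\fc$. Hence $\fc\OO_{Z,z^\natural}=\fb\OO_{Z,z^\natural}$ is invertible, and $\OO_{Z,z^\natural}$ dominates $O$. We conclude that $\OO_{Z,z^\natural}=O$.

Consequently, at $z^\natural$ the ideal $\fa\OO_Z$ is invertible and $Z$ is lci. The projection and the action are smooth morphisms $\bG\times Z\to Z$, which send $\gamma(z)$ to $z$ and to $z^\natural$ respectively. By \ref{F:Avr}, the scheme $Z$ is lci at $z$ as well.

It remains to arrange that $\fb$ contains a power of $\rho$. Let $\fd\subset R$ be the ideal generated by the coefficients of the polynomials in $\fc$, so that $\fb\subset\fd B$. A homogeneous component of an element of $\fc$ has the form $\rho^jh(x)$, and $\fb[1/\rho]$ contains all Hasse derivatives of $h$. By Taylor's formula
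\[
(\partial^{(\alpha)}h)(0)=\sum_\beta\binom{\alpha+\beta}{\alpha}(-x)^\beta\,\partial^{(\alpha+\beta)}h,
\]
it contains the coefficients of $h$. Thus $\fb[1/\rho]=\fd B[1/\rho]$. Since $\fd$ is invertible, $\fd^{-1}\fb$ is an invariant ideal with the same blow-up as $\fb$, and it contains a power of $\rho$.
\end{proof}

\section{Slices}\label{Sec:Slices}
In this section we pull an adapted ideal back to an affine $R$-scheme, and show that its blow-up is syntomic. We first compute the reduction of a small ball.

\subsection{Dilatations}\label{Par:Dil}
Let $A$ be an $R$-algebra of finite type and $t\in A$ a non-zero divisor, such that $\Spec A[1/t]$ is syntomic over $R$ of pure relative dimension $d$. Let $n\geq1$ be such that
\begin{equation}\label{Eq:Fitt}
t^n\in\Fitt_{d+1}(\Omega_{A/R}).
\end{equation}
Recall that $\Fitt_i$ cuts out the locus where the fibre has dimension greater than $i$. So such an $n$ exists precisely when $\Spec A[1/t]$ has hypersurface singularities. We speak of the \emph{smooth case} if moreover $t^n\in\Fitt_d(\Omega_{A/R})$.

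Let $V$ be a discrete valuation ring with an $R$-algebra structure, and let $s:A\to V$ be an $R$-algebra map such that $\epsilon\coloneqq s(t)^n$ is neither zero nor a unit. Write $I$ for the kernel of the induced map $A_V\coloneqq A\otimes_RV\to V$. The \emph{dilatation} is the subring $A_V[I/\epsilon]$ of $A_V[1/\epsilon]$. It is flat over $V$. The map $s$ extends to it by sending $I/\epsilon$ to zero, and we call the closed point of this section the \emph{origin}.

\begin{Lem}\label{Lem:Dil}
The dilatation is lci at the origin. In the smooth case, it is smooth over $V$ at the origin.
\end{Lem}

\begin{proof}
Write $A_V=V[y_1,\dots,y_e]/(f_1,\dots,f_l)$ with $I=(y_1,\dots,y_e)$ and $e>d$. Put $c\coloneqq e-d$ in the smooth case, and $c\coloneqq e-d-1$ otherwise. The linear parts of the $f_i$ give a presentation of $\Omega_{A/R}\otimes_AV$. So $\epsilon$ lies in the ideal of $c\times c$ minors of their matrix. By the theory of elementary divisors, after linear changes of the $y_i$ and of the $f_i$ we have
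\[
f_i=\delta_iy_i+(\text{terms of degree}\geq2)\qquad\text{for }i\leq c,
\]
where each $\delta_i\in V$ divides $\epsilon$.

The dilatation is a quotient of $V[u_1,\dots,u_e]$, via $u_i\mapsto y_i/\epsilon$. For $i\leq c$, the polynomial $g_i\coloneqq f_i(\epsilon u)/(\delta_i\epsilon)$ lies in the kernel. It has coefficients in $V$, and is equal to $u_i$ up to terms of degree $\geq2$. Thus $V[u]/(g_1,\dots,g_c)$ is smooth of relative dimension $e-c$ at the origin. Let $O$ be its local ring there, which is regular, and write the local ring of the dilatation as $O/\fq$.

The element $t/s(t)$ lies in $1+(u_1,\dots,u_e)$, so it is a unit of $O/\fq$. Hence $(O/\fq)[1/\epsilon]$ is a localization of $A[1/t]\otimes_R\Frac V$, which is Cohen--Macaulay of pure dimension $d$. Since $O/\fq$ is flat over $V$, each of its associated primes therefore has a residue field of transcendence degree $d$ over $\Frac V$. It thus has height $e-c-d$ in $O$. In the smooth case this height is zero, so $\fq=0$. Otherwise $\fq$ is unmixed of height one in the factorial ring $O$, hence principal.
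\end{proof}

\subsection{Pulling back an adapted ideal}
\begin{Def}
A \emph{slice} consists of $(A,t,n)$ as in \S\ref{Par:Dil}, together with a morphism $\varphi$ from $X\coloneqq\Spec A$ to $\A^N$, such that
\[
\tilde\varphi:T\times X\to\A^N,\qquad(\tau,x)\mapsto\tau\varphi(x)
\]
is unramified at the points where $t$ vanishes. We write $\iota$ for the morphism $(\varphi,t^n):X\to M$.
\end{Def}

Let $\fb\subset B$ be an invariant ideal which contains a power of $\rho$, and put $Z=\Bl_\fb M$. Given a slice, let $X'$ be the blow-up of $X$ in the inverse image ideal $\iota^{-1}\fb$. This ideal contains a power of $t$. The morphism $\iota$ lifts to $\iota':X'\to Z$, and we define
\[
\psi':\bG\times X'\to Z,\qquad(g,x')\mapsto g\cdot\iota'(x').
\]

\begin{Prop}\label{Prop:Slice}
For each slice there is a non-zero ideal $\fa\subset B$ with the following property. If $\fb$ is adapted to $\fa$, and $x'\in X'$ is a point where $t$ vanishes, then $\psi'$ is flat at $\gamma(x')$ and its fibre is lci at that point. In the smooth case, the fibre is regular at that point. In particular, $X'$ is syntomic over $R$.
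\end{Prop}

\begin{proof}
Put $U\coloneqq\Spec A[1/t]$ and $M^\circ\coloneqq\Spec B[1/\rho]$. Consider
\[
\psi:\bG\times X\to M,\qquad(\tau,\sigma,u,x)\mapsto\big(\tau(\varphi(x)+t(x)^nu),\ \sigma t(x)^n\big).
\]
The inverse image of $M^\circ$ is $\bG\times U$. On it, one can solve for $\sigma$ and $u$ in terms of $\tau$, $x$ and the image point. This identifies $\psi$ over $M^\circ$ with the projection $T\times U\times M^\circ\to M^\circ$, which is flat. By \ref{F:Flat} there is an ideal $\fa$, trivial on $M^\circ$, such that the strict transform of $\bG\times X$ is flat over $\Bl_\fa M$. Let $\fb$ be adapted to $\fa$, and write $\gamma\coloneqq\gamma(x')$.

We first show flatness. By invariance, $\psi^{-1}\fb$ is the pull-back of $\iota^{-1}\fb$ along the projection to $X$. Its blow-up is therefore $\bG\times X'$, which is thus a closed subscheme of $(\bG\times X)\times_MZ$. It is the schematic closure of the locus $\rho\neq0$, because $t$ is a non-zero divisor on $X'$.

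Let $Z_\fa\subset Z$ be the open subset where $\fa\OO_Z$ is invertible. It maps to $\Bl_\fa M$. Pulling back the flat strict transform gives a closed subscheme of $(\bG\times X)\times_MZ_\fa$ which is flat over $Z_\fa$ and contains the locus $\rho\neq0$. So this subscheme is also the schematic closure of that locus. Hence $\psi'$ is flat over $Z_\fa$. Finally, $\psi'(\gamma)=\iota'(x')^\natural$ lies in $Z_\fa$, as $\fb$ is adapted to $\fa$.

We now compute the fibre. Choose a discrete valuation ring $V$ and a morphism $\Spec V\to\bG\times X'$ which sends the closed point to $\gamma$ and the generic point into $\bG\times U$ \cite[Tag 054F]{Stacks}. Its composition with $\psi'$ lands in $Z_\fa$. Put
\[
S'\coloneqq(\bG\times X')\times_Z\Spec V,\qquad S\coloneqq(\bG\times X)\times_M\Spec V .
\]
Then $S'$ is a $V$-flat closed subscheme of $S$ with the same generic fibre, and it comes with a section. Its closed fibre is obtained from the fibre of $\psi'$ by a field extension. Being lci and being regular both descend along flat local maps. So it is enough to show that $S'$ is lci at the closed point of the section, and that it is smooth over $V$ there in the smooth case.

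Let $(g,s)$ be the induced $V$-point of $\bG\times X$. Translating by $g^{-1}$, we may assume that $g=1$. Put $\epsilon\coloneqq s(t)^n$, and let $\tilde A$ be the coordinate ring of $T\times X$. In the coordinates $v\coloneqq-\sigma^{-1}\tau u$, the coordinate ring of $S$ is
\[
\tilde A_V[v_1,\dots,v_N,\sigma^{\pm1}]\Big/\big(\epsilon v_j-(\tilde\varphi_j-\varphi_j(s)),\ \ \sigma t^n-\epsilon\big).
\]
Hence the coordinate ring of $S'$ is the $\tilde A_V$-subalgebra of $\tilde A_V[1/\epsilon,1/t]$ generated by the elements $(\tilde\varphi_j-\varphi_j(s))/\epsilon$ and $(t^n/\epsilon)^{\pm1}$.

Let $I\subset\tilde A_V$ be the ideal of the section $(1,s)$. A section of an unramified morphism is an open immersion. Therefore the elements $\tilde\varphi_j-\varphi_j(s)$ generate $I$ near the closed point of this section. Moreover, $t^n/\epsilon\in1+I/\epsilon$ is a unit at the origin of $\tilde A_V[I/\epsilon]$. So the local ring of $S'$ in question is the local ring of this dilatation at the origin. The triple $(\tilde A,t,n)$ satisfies the hypotheses of \S\ref{Par:Dil} with $d+r$ in place of $d$, since $\Fitt_{i+r}(\Omega_{\tilde A/R})=\Fitt_i(\Omega_{A/R})\tilde A$. The claim on the fibre now follows from Lemma \ref{Lem:Dil}.

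As $Z$ is lci, \ref{F:Avr} shows that $\bG\times X'$ is lci at $\gamma$, and then that $X'$ is lci at $x'$. The rest of $X'$ is the syntomic $R$-scheme $U$. Since $U$ is schematically dense, $X'$ is flat over $R$, and hence syntomic.
\end{proof}

\section{Syntomic models}\label{Sec:Models}
A scheme need not admit any useful morphism to affine space. We show that after a blow-up its boundary does, up to a torus action and to any finite order. By invariance, this suffices to glue.

\subsection{Coordinates along the boundary}
A quasi-compact and quasi-separated scheme is \emph{divisorial} if it is covered by affine open subsets which are non-vanishing loci of sections of line bundles. For a scheme $X$ with a given invertible ideal $\II$, and any $X$-scheme $S$, write $S_n$ for the closed subscheme defined by $\II^n\OO_S$.

\begin{Lem}\label{Lem:Divisorial}
If $X$ is Noetherian, then there is a blow-up $S\to X$ with centre supported in $X_1$ such that $S_n$ is divisorial for all $n$.
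\end{Lem}

\begin{proof}
Cover $X$ by finitely many affine open subsets $X^i$, and let $\JJ_i\supset\II$ be an ideal that defines the closed subset $X_1\smallsetminus X^i$. Let $S$ be the blow-up in $\prod_i\JJ_i$, and write $\JJ_i\OO_S=\OO_S(-E_i)$. Then $\LL\coloneqq\OO_S(-\sum E_i)$ is ample relative to $X$. The open subset $S_n\smallsetminus E_i$ is the inverse image of the affine scheme $X^i_n$, so $\LL$ is ample on it. It is thus covered by affine non-vanishing loci of sections $f$ of powers of $\LL$. Let $e_i$ be the canonical section of $\OO_S(E_i)$. For large $m$, the section $fe_i^m$ extends to $S_n$. After one more multiplication by $e_i$, the extension has the same non-vanishing locus as $f$.
\end{proof}

The next lemma is well known; compare \cite{BS}.

\begin{Lem}\label{Lem:Torsor}
Let $S$ be a divisorial scheme of finite type over a ring. Then there are a split torus $T$, a $T$-torsor $\tilde S\to S$, a diagonal action of $T$ on some $\A^N$, and an equivariant immersion $\tilde S\to\A^N$.
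\end{Lem}

\begin{proof}
Choose sections $f_1,\dots,f_r$ of line bundles $\LL_1,\dots,\LL_r$ whose non-vanishing loci are affine and cover $S$. Let $\tilde S$ be the relative spectrum of $\bigoplus_{\lambda\in\Z^r}\LL_1^{\lambda_1}\otimes\dots\otimes\LL_r^{\lambda_r}$. The locus $f_i\neq0$ in $\tilde S$ is affine, and its coordinate ring $\Gamma(\tilde S,\OO)[1/f_i]$ is finitely generated. Choose homogeneous global functions $x_1,\dots,x_N$, including the $f_i$, which generate each of these rings after inverting $f_i$. They define a closed immersion into the union of the open subsets $f_i\neq0$ of $\A^N$.
\end{proof}

\subsection{The main theorem}
\begin{Thm}\label{Thm:Main}
Let $X$ be an $R$-scheme of finite type and $U\subset X$ an open subscheme with hypersurface singularities.
\begin{enumerate}
\item There is a $U$-admissible blow-up $X'\to X$ such that $X'$ is syntomic over $R$ and $X'\smallsetminus U$ is the support of an effective Cartier divisor.
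\item Suppose that $U$ is smooth over $R$, and let $W\subset U$ be a closed subscheme of pure relative dimension with hypersurface singularities. Then $X'$ can be chosen such that the schematic closure $W'$ of $W$ is syntomic over $R$ and $W'\to X'$ is a regular immersion.
\end{enumerate}
\end{Thm}

\begin{proof}
By \ref{F:Adm} we may replace $X$ by a $U$-admissible blow-up, and we may assume that $U$ has pure relative dimension $d$. After blowing up the complement of $U$, this complement is defined by an invertible ideal $\II$. By Lemma \ref{Lem:Divisorial}, we may assume that all the $X_n$ are divisorial. Only now do we choose $n\geq2$ with
\[
\II^n\subset\Fitt_{d+1}(\Omega_{X/R}).
\]
Lemma \ref{Lem:Torsor} gives a $T$-torsor $\tilde X_n\to X_n$ and an equivariant immersion $\tilde X_n\to\A^N$. We use these $T$ and $\A^N$ in \S\ref{Sec:Inv}.

Cover $X$ by finitely many affine open subsets $\Spec A_i$ on which $\II$ has a generator $t_i$, and such that the torsor has a section over $\Spec A_i/(t_i^n)$. This section gives a morphism $\Spec A_i/(t_i^n)\to\A^N$, which we lift to $\varphi_i:\Spec A_i\to\A^N$. The morphism $\tilde\varphi_i$ is an immersion modulo $t_i^n$. Since $n\geq2$, it is unramified at the points where $t_i$ vanishes. So $(A_i,t_i,n,\varphi_i)$ is a slice. Let $\fa_i$ be the ideal given by Proposition \ref{Prop:Slice}. By Theorem \ref{Thm:Inv}, there is an ideal $\fb$ adapted to $\prod_i\fa_i$.

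We claim that the ideals $\iota_i^{-1}\fb$ agree on overlaps. They are trivial on $U$, so consider a point $x\in X_1$ which lies in the $i$-th and the $j$-th open subset. We have $t_j^n=\sigma t_i^n$ for a unit $\sigma\in\OO_{X,x}$. The two sections of the torsor differ by a point of $T$ over $\OO_{X,x}/(t_i^n)$, which lifts to some $\tau\in T(\OO_{X,x})$. Then $\varphi_j\equiv\tau\varphi_i$ modulo $t_i^n$, so that
\[
\varphi_j=\tau(\varphi_i+t_i^nu)\qquad\text{for some }u\in\OO_{X,x}^N .
\]
In other words, $\iota_j=(\tau,\sigma,u)\cdot\iota_i$ over $\OO_{X,x}$. The claim follows from the invariance of $\fb$.

The blow-up $X'$ of $X$ in the glued ideal is $U$-admissible, and it is syntomic by Proposition \ref{Prop:Slice}. The ideal $\II\OO_{X'}$ is invertible and defines $X'\smallsetminus U$. This proves (1).

For (2), make the same reductions, and let $\overline W\subset X$ be the schematic closure of $W$. Choose $n$ so large that $\II^n\subset\Fitt_d(\Omega_{X/R})$, and that \eqref{Eq:Fitt} holds on $\overline W$ for the relative dimension of $W$. The slices above are then in the smooth case, and they restrict to slices on $\overline W$. Choose $\fb$ adapted to the ideals of all these slices. The closure $W'$ is the blow-up of $\overline W$ in the restriction of the glued ideal, so it is syntomic.

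The immersion $W\to U$ is regular by \ref{F:CI}. Let $x'\in W'\smallsetminus W$. By Proposition \ref{Prop:Slice}, both $\bG\times W'$ and $\bG\times X'$ are flat over $Z$ at $\gamma(x')$. At this point the fibre of the first is lci and the fibre of the second is regular. The immersion of the fibres is thus regular by \ref{F:CI}. By flatness, so is $\bG\times W'\to\bG\times X'$ at $\gamma(x')$ \cite[19.2.4]{EGA}. By flat descent, $W'\to X'$ is regular at $x'$.
\end{proof}

\subsection{Consequences}
For any $R$-scheme of finite type, the locus of hypersurface singularities is open. Indeed, the syntomic locus is open, the relative dimension is locally constant on it, and the dimension of the fibres of $\Omega$ is upper semicontinuous.

\begin{Cor}\label{Cor:Models}
Every smooth proper $K$-scheme has a proper syntomic model over $R$. More precisely, every proper flat model has a syntomic blow-up with the same generic fibre.
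\end{Cor}

\begin{proof}
A proper flat model exists, by spreading out, Nagata compactification, and taking the schematic closure of the generic fibre. Its smooth locus contains the generic fibre, and we apply Theorem \ref{Thm:Main} to this locus.
\end{proof}

If we start from a projective model, then the syntomic model is projective as well.

\begin{Exm}\label{Exm:Regular}
Suppose that $K$ and all residue fields of $R$ are perfect, as for the ring of integers of a number field. Then a regular flat $R$-scheme $U$ of finite type has hypersurface singularities. Indeed, $U$ is syntomic, and a local ring $O$ of a fibre is either regular or a quotient of a regular local ring by one element. So the embedding dimension of $O$ is at most $\dim O+1$. Over a perfect field, the dimension of the fibre of $\Omega$ is the sum of this embedding dimension and the transcendence degree of the residue field.
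\end{Exm}

\begin{Cor}
Let $R$ be as in Example \ref{Exm:Regular}, and let $X$ be a reduced flat $R$-scheme of finite type.
\begin{enumerate}
\item There is a birational blow-up $X'\to X$, with $X'$ syntomic over $R$, which is an isomorphism over the regular locus of $X$.
\item Given a coherent ideal $\JJ$ with nowhere dense zero locus, there is a birational blow-up $X'\to X$, with $X'$ syntomic over $R$ and $\JJ\OO_{X'}$ invertible, which is an isomorphism over the regular locus of $X\smallsetminus V(\JJ)$.
\item If $X$ is regular and separated, then it is the complement of an effective Cartier divisor in a proper syntomic $R$-scheme.
\end{enumerate}
\end{Cor}

\begin{proof}
For (1), apply Theorem \ref{Thm:Main} to the locus of hypersurface singularities. It contains the regular locus, and is therefore dense. For (2), apply (1) to $\Bl_\JJ X$. For (3), apply Theorem \ref{Thm:Main} to the open subscheme $X$ of a Nagata compactification.
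\end{proof}

\section{Formal models}\label{Sec:Formal}
Fix a complete discretely valued field $K_0$ with uniformizer $\pi$, and an algebraic extension $K_\infty$ of $K_0$ with completion $C$. Let $V_\infty$ be the valuation ring of $K_\infty$. It is henselian, it is the union of the valuation rings $R$ of the finite subextensions, and $V_\infty/\pi^m=\OO_C/\pi^m$ for all $m$. Each such $R$ is a discrete valuation ring, and $R\to V_\infty$ is faithfully flat.

\subsection{Algebraization}
We use Raynaud's theory of admissible formal schemes and admissible blow-ups as in \cite{BL}. For an admissible formal $\OO_C$-scheme $\fX$, write $\fX_m$ for its reduction modulo $\pi^m$. We call $\fX$ \emph{syntomic} if each $\fX_m$ is syntomic over $\OO_C/\pi^m$.

We need the following theorem of Elkik \cite[Thm.\ 7 and Rem.\ 2(c)]{Elk}; see also \cite[\S 3.1]{Tem}. If $\Spf\mathcal A$ is an affine admissible formal $\OO_C$-scheme with smooth generic fibre, then $\mathcal A$ is the $\pi$-adic completion of a flat, finitely presented $V_\infty$-algebra $A$ such that $A[1/\pi]$ is smooth over $K_\infty$.

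Suppose that the generic fibre has pure dimension $d$. Then we may assume the same of $A[1/\pi]$. Indeed, the components of other dimensions do not meet the generic fibre of $\Spf\mathcal A$, so passing to the closure of the $d$-dimensional part does not change the completion.

\subsection{Existence of syntomic formal models}
\begin{Thm}\label{Thm:Formal}
Every quasi-compact admissible formal $\OO_C$-scheme with smooth generic fibre has an admissible blow-up which is syntomic over $\OO_C$. In particular, every smooth, quasi-compact and quasi-separated rigid space over $C$ has a syntomic formal model, and these are cofinal among all of its formal models.
\end{Thm}

\begin{proof}
The second statement follows from the first by Raynaud's theorem on the existence of formal models \cite{BL}.

Let $\fX$ be as in the first statement. We may replace it by an admissible blow-up. A decomposition of the generic fibre into disjoint open subspaces extends to such a blow-up, so we may assume that the generic fibre has pure dimension $d$. The proof of Lemma \ref{Lem:Divisorial} applies to $\fX$, with $\II=(\pi)$ and finitely generated open ideals $\JJ_i$. We may thus also assume that all the $\fX_n$ are divisorial.

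Cover $\fX$ by finitely many affine open subsets, and write them as the completions of schemes $\Spec A_i$ as in Elkik's theorem. Choose $n\geq2$ such that $\pi^n\in\Fitt_d(\Omega_{A_i/V_\infty})$ for all $i$. By Lemma \ref{Lem:Torsor}, there are a $T$-torsor $\tilde\fX_n\to\fX_n$ and an equivariant immersion $\tilde\fX_n\to\A^N$ over $\OO_C/\pi^n$. After refining the cover by localizing the $A_i$, we may assume that the torsor has a section over each $\Spec A_i/(\pi^n)$. Lift the resulting morphisms to $\varphi_i:\Spec A_i\to\A^N$. As before, the $\tilde\varphi_i$ are unramified where $\pi$ vanishes.

The finitely many pairs $(A_i,\varphi_i)$ descend to pairs $(A_i^0,\varphi_i^0)$ over the valuation ring $R$ of a finite subextension. By faithful flatness of $R\to V_\infty$, each $(A_i^0,\pi,n,\varphi_i^0)$ is a slice over $R$. Let $\fa_i$ be its ideal from Proposition \ref{Prop:Slice}, and let $\fb\subset R[x,\rho]$ be adapted to $\prod_i\fa_i$. Pulling back $\fb$ along $(\varphi_i,\pi^n)$ gives a finitely generated open ideal on the $i$-th open subset of $\fX$.

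Let $\Spf\mathcal A$ be an affine open subset of the intersection of the $i$-th and the $j$-th open subset. The two sections of the torsor differ by an element of $T(\mathcal A/\pi^n)$. It lifts to some $\tau\in T(\mathcal A)$, because $\mathcal A$ is $\pi$-adically complete. Then $\varphi_j=\tau(\varphi_i+\pi^nu)$ for some $u\in\mathcal A^N$. Since $\fb$ is invariant, the local ideals glue to an open ideal on $\fX$.

Let $\fX'$ be the admissible blow-up in this ideal. Over the $i$-th open subset, it is the $\pi$-adic completion of $X_i'\times_R\Spec V_\infty$, where $X'_i$ is the blow-up of $\Spec A_i^0$ in the inverse image of $\fb$. By Proposition \ref{Prop:Slice}, the scheme $X_i'$ is syntomic over $R$. Hence each $\fX'_m$ is syntomic over $\OO_C/\pi^m$.
\end{proof}

\end{document}
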